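\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb,enumitem}
\usepackage[title]{appendix}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{assume}[thm]{Assumptions}
\newcommand{\abs}[1]{\lvert#1\rvert}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\E}{\operatorname{\mathbb{E}}}
\newcommand{\emb}{\operatorname{emb}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\calB}{\mathcal{B}}
\newcommand{\calE}{\mathcal{E}}
\newcommand{\calK}{\mathcal{K}}
\newcommand{\trans}{^{\mathsf T}}
\let\eps=\varepsilon

\begin{document}

\title{Asymptotic enumeration of spanning subgraphs\\ by a convergent cumulant expansion}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $H$ be any graph with $n$ vertices and maximum degree at most $\Delta$.
Let $G$ be a regular graph with $n$ vertices, density $p$ and second eigenvalue
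at most $\gamma p^\Delta n$, where $\gamma>0$ is a small constant.
We determine the number of copies of $H$ in $G$ to any relative precision,
by a cumulant series that converges geometrically.
For $\Delta=2$ the eigenvalue condition is best possible apart from the constant.
The same kind of series counts embeddings into super-regular pairs, as in the
blow-up lemma. When $G$ is dense and quasirandom we also obtain a closed formula,
with relative error $o(1)$, consisting of a maximum entropy term and a determinant.
The main step is to show that a polynomial which counts embeddings has no zeros
in a large disc. We do this by representing the requirement that an embedding be
injective as a Markov chain on complex vertex weights.
\end{abstract}

\section{Introduction}\label{s:intro}

Let $G$ and $H$ be graphs with the same number $n$ of vertices.
An \textit{embedding} of $H$ in $G$ is a bijection between their vertex sets
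that takes edges of $H$ to edges of $G$.
We write $\emb(H,G)$ for the number of embeddings, so that $G$ has
$\emb(H,G)/\abs{\operatorname{Aut}H}$ subgraphs isomorphic to $H$.

Isaev and McKay~\cite{IM} used a cumulant expansion to count the spanning
subgraphs of a dense graph $G$ with a given degree sequence. Their relative error
can be any negative power of $n$, provided the degrees are at least a power of $n$.
A finer problem is to prescribe the isomorphism type of the subgraph.
There are precise results on this problem when $G$ is random; see
Janson~\cite{Janson} and Greenhill, Isaev and McKay~\cite{GIM}.

When $G$ is given, it is already difficult to show that $\emb(H,G)>0$.
For dense quasirandom $G$ and $H$ of bounded degree, this is the blow-up lemma of
Koml\'os, S\'ark\"ozy and Szemer\'edi~\cite{KSS}.
Suppose instead that $G$ is regular with density $p$ and second eigenvalue $\lambda$.
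Allen, B\"ottcher, H\`an, Kohayakawa and Person~\cite{ABHKP} proved a sparse
blow-up lemma for maximum degree $\Delta$ when $\lambda$ is at most a small multiple
of $p^{\max\{4,(3\Delta+1)/2\}}n$.
Morris~\cite{Morris} showed that a small multiple of $p^\Delta n$ is enough for
$K_{\Delta+1}$-factors, and for all $H$ when $\Delta=2$.
Trees of bounded degree require only a small multiple of $pn$~\cite{trees}.

Estimates of the number of embeddings have mostly been for special $H$ and have had
exponentially large error factors. Examples are the counts of Hamilton cycles by
Frieze~\cite{Frieze}, Krivelevich~\cite{Kriv}, and Cuckler and Kahn~\cite{CK}.
Relative error $o(1)$ has been achieved for structures of matching type, such as
permanents and hafnians of dense matrices~\cite{McC,Yi} and transversals of
quasirandom Latin squares~\cite{EMM}.
Barvinok and Sober\'on~\cite{BS} allow any $H$ of bounded degree and any precision,
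but their host must be a complete graph with all edge weights close to~1.

We know of no earlier asymptotic formula for $\emb(H,G)$ that applies to all $H$ of
bounded degree, even when $G$ is a Paley graph. We will give one.
It holds under the condition $\lambda\le\gamma p^\Delta n$, which allows $G$ to be
sparse, and it needs no structure in $H$ such as large girth or small separators.
The correction to the naive estimate $n!\,p^{e(H)}$ can be exponential in $n$, and
we determine it to any precision. Unlike the expansion in~\cite{IM}, our series is
shown to converge, so its small parameter does not need to tend to zero.
On the other hand, we ask for stronger expansion of $G$ than~\cite{IM} does, and we
treat bounded degrees, so neither result contains the other.

\subsection{Statement of the main results}\label{s:results}

We begin with a weighted problem. Fix integers $\Delta\ge2$ and $r\ge1$ and a number
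$M\ge1$. Let $H$ have maximum degree at most $\Delta$ and vertex set
$U=U_1\cup\cdots\cup U_r$, and let $V=V_1\cup\cdots\cup V_r$, where all the parts
are disjoint and have size $n\ge2$. Edges of $H$ may lie inside a part.
For $u\in U_i$ put $V_u:=V_i$. We write $uv\in H$ for an edge and $e(H)$ for the
number of edges.

For a function $f$ on $V_i$, let $\bar f$ be its mean and let $\norm f_q$ be its
$L^q$ norm for the uniform \textit{probability} measure. Functions are multiplied
pointwise. A kernel $K$ on $V_i\times V_j$ acts by
$(Kf)(x)=n^{-1}\sum_y K(x,y)f(y)$, and $\norm K$ is its operator norm on $L^2$.

Each vertex $u$ has a real function $b_u$ on $V_u$. Each edge $uv$ has a real kernel
$W_{uv}$ on $V_u\times V_v$, with $W_{vu}(y,x)=W_{uv}(x,y)$. Put $K_{uv}:=W_{uv}-1$.

\begin{assume}\label{assumptions}
There are $p,\gamma\in(0,1]$ such that the following hold for all vertices $u$ and
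all edges $uv$, taken in either order.
\begin{itemize}[noitemsep,topsep=0pt]
\item[(a)] $0\le W_{uv}\le1/p$ and $\norm{K_{uv}1}_\infty\le\gamma$.
\item[(b)] $\norm{K_{uv}}\le\gamma p^{\Delta-1}$.
\item[(c)] $\norm{b_u}_\infty\le M$, $\norm{b_u}_2\le\gamma p^{1/2}$, and
  $\sum_{u\in U_i}b_u=0$ for each $i$.
\item[(d)] $pn\ge\gamma^{-1/2}\log n$.
\end{itemize}
\end{assume}

Constants implied by $O(\,)$ and $\Omega(\,)$ depend only on $\Delta$, $r$ and $M$,
or on $\Delta$, $r$ and $\alpha$ when a parameter $\alpha$ is present.
The same is true of the meaning of ``sufficiently small''.
In particular, none of these depends on $n$, $p$, $\gamma$ or the number of terms
taken in a series.

Let $\pi:U\to V$ be a uniformly random bijection that maps each $U_i$ to $V_i$. Define
\[
 P(z):=\E\prod_{u\in U}\bigl(1+zb_u(\pi u)\bigr)
          \prod_{uv\in H}\bigl(1+zK_{uv}(\pi u,\pi v)\bigr),
 \qquad \log P(z)=\sum_{k\ge1}a_kz^k .
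\]
Thus $a_k$ is the coefficient of $z^k$ in the cumulant series
$\sum_j\kappa_j(X_z)/j!$, where $X_z$ is the logarithm of the random product.
Only the first $k$ cumulants contribute to $a_k$.

\begin{thm}\label{mainthm}
Suppose Assumptions~\ref{assumptions} hold with $\gamma$ sufficiently small, and put
$R:=\gamma^{-1/(18\Delta^3)}$. Then $P(z)\ne0$ for $\abs z<R/2$.
Moreover, for every $m\ge1$,
\[
  P(1)=\exp\biggl(\,\sum_{k<m}a_k+O\bigl(n(2/R)^m\bigr)\biggr).
\]
\end{thm}

An \textit{$(n,d,\lambda)$-graph} is a $d$-regular graph with $n$ vertices whose
adjacency matrix $A$ has all eigenvalues but the largest in $[-\lambda,\lambda]$.

\begin{thm}\label{regularthm}
Let $G$ be an $(n,d,\lambda)$-graph with $d\ge1$, and put $p:=d/(n-1)$.
Suppose that $\lambda\le\gamma p^\Delta n$, where $\gamma$ is sufficiently small.
Let $H$ be any graph with $n$ vertices and maximum degree at most $\Delta$.
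Define $a_k$ using $r=1$, $b_u=0$ and $K_{uv}(x,y)=A_{xy}/p-1$ for $x\ne y$.
Then, for every $m\ge1$,
\[
  \emb(H,G)=n!\,p^{e(H)}
  \exp\biggl(\,\sum_{k<m}a_k+O\bigl(n\gamma^{m/(20\Delta^3)}\bigr)\biggr).
\]
\end{thm}
\begin{proof}
Clearly $\emb(H,G)=n!\,p^{e(H)}P(1)$. The diagonal of the kernel does not affect $P$,
so we set $K_{uv}(x,x)=0$. We check Assumptions~\ref{assumptions} with $2\gamma$ in
place of $\gamma$. We have $K_{uv}1=0$, which gives (a), and (c) is trivial.
Since $\lambda\ge1$, we have $n\ge1/\gamma$ and
$\norm{K_{uv}}\le(\lambda/p+1)/n\le2\gamma p^{\Delta-1}$, which is (b).
The trace of $A^2$ shows that $\lambda^2\ge p(n-d)$.
If $p\le\frac12$, this gives $p^3n\ge p^{2\Delta-1}n\ge1/(2\gamma^2)\ge1$.
So $pn\ge n^{2/3}$ in all cases, and (d) follows. Now apply Theorem~\ref{mainthm}.
\end{proof}

Here $a_k$ is a polynomial in the numbers of copies in $H$ and in $G$ of the graphs
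with at most $k$ edges, with coefficients depending on $n$ and $p$. It can be computed
in time $n^{O(k)}$. If $\lambda\le p^\Delta n^{1-\sigma}$ for fixed $\sigma>0$, a
bounded number of terms gives relative error $O(n^{-q})$ for any fixed $q$.
If $\gamma$ is constant, $O(q\log n)$ terms do so.
The count is in particular positive. Alon~\cite{Alon} constructed triangle-free graphs
with $\lambda=O(p^2n)$, so the hypothesis has the right order for $\Delta=2$.
We do not know if that is so for larger $\Delta$.

\smallskip
Next let $G$ be a graph on $V$, not necessarily regular. Let $e(X,Y)$ be the number of
ordered adjacent pairs in $X\times Y$ and put $p_{ij}:=e(V_i,V_j)/n^2$.
Call $(V_i,V_j)$ \textit{$(\eps,\alpha)$-super-regular} if each vertex of either set has
at least $\alpha n$ neighbours in the other, and
\[
  \bigl\lvert e(X,Y)-p_{ij}\abs X\abs Y\bigr\rvert\le\eps n^2
  \qquad(X\subseteq V_i,\ Y\subseteq V_j).
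\]
We allow $i=j$. Let $i(u)$ be the index of the part that contains $u$.
For $x\in V_i$, $y\in V_j$, $i=i(u)$ and $j=i(v)$, define
\begin{equation}\label{scaling}
\begin{aligned}
 \nu_{ij}(x)&:=\frac{e(\{x\},V_j)}{p_{ij}n}, &
 W_{uv}(x,y)&:=\frac{A_{xy}}{p_{ij}\,\nu_{ij}(x)\,\nu_{ji}(y)},\\
 h_u(x)&:=\prod_{v:uv\in H}\nu_{i\,i(v)}(x), &
 h(x)&:=\frac1n\sum_{u\in U_i}h_u(x),\qquad b_u:=\frac{h_u}{h}-1 .
\end{aligned}
\end{equation}

\begin{thm}\label{blowup}
Let $\alpha>0$, let $\eps$ be sufficiently small and let $n\ge1/\eps$.
Suppose that $(V_{i(u)},V_{i(v)})$ is $(\eps,\alpha)$-super-regular for every $uv\in H$.
Define $a_k$ using~\eqref{scaling}. Then, for every $m\ge1$, the number of embeddings
of $H$ in $G$ that map each $U_i$ to $V_i$ is
\[
  (n!)^r\prod_{uv\in H}p_{i(u)i(v)}\prod_{x\in V}h(x)\;
  \exp\biggl(\,\sum_{k<m}a_k+O\bigl(n\eps^{m/(60\Delta^3)}\bigr)\biggr).
\]
\end{thm}
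\begin{proof}
By~\eqref{scaling}, the number of embeddings is $P(1)$ times the factors in front of
the exponential. By Lemma~\ref{cutnorm}, the kernel $A_{xy}-p_{ij}$ on $V_i\times V_j$
has norm $O(\eps^{1/3})$. Applying it to the constant function gives
$\norm{\nu_{ij}-1}_2=O(\eps^{1/3})$.
Since $\alpha\le\nu_{ij}\le1/\alpha$, the same bound holds for $1/\nu_{ij}-1$, $h_u-1$,
$h-1$ and $b_u$. Now
\begin{align*}
 K_{uv}(x,y)&=\frac{A_{xy}/p_{ij}-1}{\nu_{ij}(x)\nu_{ji}(y)}
      +\Bigl(\frac1{\nu_{ij}(x)\nu_{ji}(y)}-1\Bigr),\\
 (K_{uv}1)(x)&=\frac1n\sum_{y\in V_j}\frac{A_{xy}}{p_{ij}\nu_{ij}(x)}
      \Bigl(\frac1{\nu_{ji}(y)}-1\Bigr),
\end{align*}
so $\norm{K_{uv}}$ and $\norm{K_{uv}1}_\infty$ are $O(\eps^{1/3})$.
Hence Assumptions~\ref{assumptions} hold with $p=\alpha^3$, $M=\alpha^{-2\Delta}$ and
$\gamma$ a constant multiple of $\eps^{1/3}$, and Theorem~\ref{mainthm} applies.
\end{proof}

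For a single dense host there is also a formula with no series. Define
\[
   \hom(w):=\sum_{\phi}\prod_{u\in U}w_{\phi(u)},
\]
where $\phi$ runs over all homomorphisms from $H$ to $G$, injective or not.
Given $\beta\in\mathbb R^V$, choose a homomorphism $\phi$ with probability proportional
to $\exp\sum_u\beta_{\phi(u)}$, and let $N_x:=\abs{\phi^{-1}(x)}$.
The analogue of the $\beta$-equations of~\cite{BH,IM} is
\begin{equation}\label{betaeqn}
   \E N_x=1\qquad(x\in V).
\end{equation}
Let $J$ be the $n\times n$ matrix of ones.

\begin{thm}\label{detthm}
Let $r=1$, fix $\alpha>0$, and fix a sufficiently small $\eps>0$.
Suppose that $(V,V)$ is $(\eps,\alpha)$-super-regular in $G$ and that $n$ is large.
Then~\eqref{betaeqn} has a solution $\beta$, unique up to adding a constant.
If $\Sigma$ is the corresponding covariance matrix of $(N_x)_{x\in V}$, then
\[
  \emb(H,G)=(1+o(1))\,\frac{n!}{n^n}\,
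   \frac{\hom(e^{\beta})}{e^{\sum_x\beta_x}}\,\det(\Sigma+J/n)^{-1/2}
\]
as $n\to\infty$, uniformly over $G$ and over all $H$ of maximum degree at most $\Delta$.
The determinant is bounded away from $0$ and $\infty$.
\end{thm}

The middle factor is the capacity of $\hom$ in the sense of Gurvits~\cite{Gurvits}, and
its logarithm is the entropy of $\phi$. The formula has the same shape as McCullagh's
approximation to the permanent~\cite{McC}. We prove it in Section~\ref{s:dense}, and give
examples in Section~\ref{s:examples}.

\subsection{Outline of the method}

Passing from a zero-free disc to a convergent series is the method of
Barvinok~\cite{Barvinok}. The work lies in finding the disc. The kernels are small only
as operators, so we must preserve cancellation while imposing injectivity.

In Sections~\ref{s:densities} and~\ref{s:weights} we drop injectivity and give the
vertices of $V$ arbitrary bounded complex weights $w$. The resulting polynomial $\Xi(w)$
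is controlled by a standard polymer recursion~\cite{Dob}.
Injectivity is restored by summing the coefficients of the square-free monomials of $\Xi$.
These sums satisfy linear equations of Mayer--Montroll type~\cite{Ruelle}, but the usual
bounds by absolute values are too weak for them.

In Section~\ref{s:proof} we show that iterating the equations amounts to running a Markov
chain on weight vectors. The chain can leave the region where $\Xi$ is controlled, and we
return it by interpolation, at a cost that is exponentially large. The spectral hypothesis
makes this cost smaller than the reciprocal of the probability of having to pay it.
Finally, a factor $n^k/(n)_k$, which also appears in~\cite{EMM}, is handled by Szeg\H o's
composition theorem. Here $(n)_k$ is the falling factorial.

\section{Densities of subgraphs}\label{s:densities}

Assumptions~\ref{assumptions} are in force from now on, with $\gamma=R^{-18\Delta^3}$ and
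$R$ sufficiently large. For any of the kernels $K=W-1$, part (a) gives $\abs K\le1/p$ and
$\abs K\le1+W$. Hence $K^2\le(1+W)/p$, and
\begin{equation}\label{Kbounds}
  \norm{K(x,\cdot)}_2^2\le3/p,\qquad
  \norm{Kf}_\infty\le3\norm f_\infty,\qquad
  \norm{Kf}_\infty\le2p^{-1/2}\norm f_2 .
\end{equation}
Let $x_u\in V_u$, for $u\in U$, be independent and uniform. Write $\E_u^x$ for expectation
conditional on $x_u=x$. Inside such expectations, $W_{st}$ and $K_{st}$ are evaluated at
$(x_s,x_t)$. The first lemma follows the usual argument of removing one edge at a time;
compare~\cite{CFZ}.

\begin{lemma}\label{positive}
For every subgraph $F$ of $H$, $u\in U$ and $x\in V_u$,
\[
  \E_u^x\prod_{st\in F}W_{st}\le(1+\gamma)^{e(F)}
  \quad\text{and}\quad
  \E_u^x\prod_{st\in F}(1+W_{st})\le3^{e(F)} .
\]
\end{lemma}
\begin{proof}
Call the first expectation $\tau(F)$ and use induction on $e(F)$.
If every edge contains $u$, then $\tau(F)$ is a product of row means and
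Assumption~\ref{assumptions}(a) applies. Otherwise, take an edge $st$ that avoids $u$.
Let $F_0$ consist of the edges that avoid both $s$ and $t$. Put
$f_s(y):=\prod_{v\ne t:\,sv\in F}W_{sv}(y,x_v)$ and define $f_t$ similarly. Then
\[
  \tau(F)-\tau(F-st)=\E_u^x\Bigl(\langle f_s,K_{st}f_t\rangle\prod_{vv'\in F_0}W_{vv'}\Bigr).
\]
Since $0\le f_s\le p^{1-\Delta}$, we have $\norm{f_s}_2^2\le p^{1-\Delta}\norm{f_s}_1$.
By Assumption~\ref{assumptions}(b), the inner product therefore has modulus at most
$\frac12\gamma(\norm{f_s}_1+\norm{f_t}_1)$. It follows that
\[
  \tau(F)\le\tau(F-st)+\tfrac12\gamma\bigl(\tau(F-t)+\tau(F-s)\bigr)\le(1+\gamma)^{e(F)} .
\]
The second bound follows by expanding the product and using $\gamma\le1$.
\end{proof}

A matching $I$ in $F$ is \textit{induced} if no other edge of $F$ has both ends in $V(I)$.
By greedy choice, any set of $k$ edges of $F$ contains an induced matching with at least
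$k/(2\Delta^2)$ edges.

\begin{lemma}\label{cancel}
Let $I$ be an induced matching in a subgraph $F$ of $H$, and let $f_v$ be a complex function
on $V_v$ for each $v\in V(F)$. Then
\[
  \Bigl\lvert\E\prod_{st\in F}K_{st}\prod_{v\in V(F)}f_v(x_v)\Bigr\rvert
  \le\gamma^{\abs I}\,3^{e(F)}\prod_{v\in V(F)}\norm{f_v}_\infty .
\]
The same holds for $\E_u^x$ in place of $\E$ if $u\notin V(I)$.
\end{lemma}
\begin{proof}
Assume that $\norm{f_v}_\infty\le1$ and condition on $x_v$ for all $v\notin V(I)$.
As $I$ is induced, the remaining average is a product over $st\in I$ of bilinear forms
$\langle g_s,K_{st}g_t\rangle$, where
$g_s(y):=f_s(y)\prod_{v\ne t:\,sv\in F}K_{sv}(y,x_v)$.
Let $\varphi_s\ge1$ be the mean over $y$ of
$\prod_{v\ne t:\,sv\in F}(1+W_{sv}(y,x_v))$.
Then $\norm{g_s}_2^2\le p^{1-\Delta}\varphi_s$, so each form has modulus at most
$\gamma\varphi_s\varphi_t$. Bound each edge that avoids $V(I)$ by $1+W$.
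What results is at most $\gamma^{\abs I}$ times the expectation of
$\prod_{st\in F-I}(1+W_{st})$, and Lemma~\ref{positive} applies.
\end{proof}

\section{Homomorphisms with complex weights}\label{s:weights}

A \textit{piece} is either a single vertex of $H$ or a connected subgraph with at least one
edge. At most $\Delta^{2k}$ pieces with $k$ edges contain a given vertex, since each is
traced by a closed walk of length $2k$. Define
\[
  \omega_F:=\begin{cases}
    zb_u(x_u),&\text{if $F$ is the single vertex $u$};\\
    z^{e(F)}\prod_{st\in F}K_{st}\prod_{v\in V(F)}(1+zb_v(x_v)),&\text{otherwise}.
  \end{cases}
\]
Expanding first over edges, and then over the vertices that are left uncovered, gives
\begin{equation}\label{expand}
  \prod_{u\in U}(1+zb_u(x_u))\prod_{st\in H}(1+zK_{st})
  =\sum_{\mathcal F}\prod_{F\in\mathcal F}\omega_F ,
\end{equation}
where $\mathcal F$ runs over all families of vertex-disjoint pieces.
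For $w\in\mathbb C^V$ put
\[
  t_F(w):=\E\Bigl(\omega_F\prod_{v\in V(F)}w_{x_v}\Bigr),\qquad
  \Xi(w):=\sum_{\mathcal F}\prod_{F\in\mathcal F}t_F(w).
\]
For $S\subseteq U$, let $\Xi_S$ be the same sum restricted to pieces inside $S$.

\begin{lemma}\label{polymer}
Suppose that $\abs{t_F(w)}\le\mu^{\max\{1,e(F)\}}$ for every piece $F$, where $\mu$ is
sufficiently small. Then, for all $u\in S\subseteq U$, we have $\Xi_S\ne0$ and
$\Xi_S/\Xi_{S-u}=1+O(\mu)$.
\end{lemma}
\begin{proof}
We have $\Xi_S=\Xi_{S-u}+\sum_Ft_F\,\Xi_{S-V(F)}$, summed over the pieces inside $S$ that
contain $u$. Assume by induction that the ratios for smaller sets lie within $\frac12$ of~1.
A piece with $k$ edges has at most $k+1$ vertices, so
\[
  \bigl\lvert\Xi_S/\Xi_{S-u}-1\bigr\rvert\le\mu+\sum_{k\ge1}(2\Delta^2\mu)^k=O(\mu),
\]
which is at most $\frac12$.
\end{proof}

In this situation we define $\log\Xi$ as a sum of principal logarithms of such ratios, for
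a fixed ordering of $U$. It is holomorphic and equal to $O(\mu n)$.

The gradient of $\log\Xi$ is not always small, but it can be large only at vertices where
the following function is not small. For $x\in V_i$ define
\[
  \sigma_w(x):=\frac1n\sum_{u\in U_i}\ \sum_{v:uv\in H}\abs{(K_{uv}w)(x)},
\]
where $K_{uv}$ acts on the restriction of $w$ to $V_v$.
By~\eqref{Kbounds} and Assumption~\ref{assumptions}(b), on each $V_i$ we have
\begin{equation}\label{sigmabounds}
  \norm{\sigma_w}_\infty=O(\norm w_\infty),\qquad
  \norm{\sigma_w}_2=O(\gamma p\norm w_\infty).
\end{equation}

\begin{lemma}\label{gradient}
Let $\abs z\le R$ and $\norm w_\infty\le64$. Then $\Xi(w)\ne0$, $\log\Xi(w)=O(n/R)$, and
\[
  \frac{\partial}{\partial w_x}\log\Xi(w)
  =O\bigl(R^{-2\Delta-4}+R^{2\Delta}\sigma_w(x)\bigr)\qquad(x\in V).
\]
\end{lemma}
\begin{proof}
For $u\in V(F)$ put $t_{F,u}(x):=\E_u^x\bigl(\omega_F\prod_{v\in V(F)-u}w_{x_v}\bigr)$.
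A piece with $k\ge1$ edges has an induced matching with at least $k/(2\Delta^2)$ edges.
If it is not a star centred at $u$, it has an induced matching that avoids $u$ and has at
least $\max\{1,(k-\Delta)/(2\Delta^2)\}\ge k/(3\Delta^2)$ edges.
The piece has at most $2k$ vertices, and $\gamma^{1/(3\Delta^2)}=R^{-6\Delta}$.
So Lemma~\ref{cancel} bounds $\abs{t_F(w)}$ by $\mu^k$, for some
\[
   \mu=O(R^{3-6\Delta})=O(R^{-2\Delta-5}).
\]
It also bounds $\abs{t_{F,u}(x)}$ by $\mu^k$ unless $F$ is a star centred at $u$.
For a single vertex, $t_F(w)=O(R\gamma)$, which we may assume is at most $\mu$ in modulus.
Lemma~\ref{polymer} now gives the first two claims.

For $x\in V_i$, the product rule gives
\[
  \frac{\partial}{\partial w_x}\log\Xi
  =\frac1n\sum_{u\in U_i}\ \sum_{F\ni u}\frac{\Xi_{U-V(F)}}{\Xi}\,t_{F,u}(x),
\]
and the ratio has modulus at most $2^{\abs{V(F)}}$. There are three kinds of term.

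Single vertices contribute $n^{-1}\sum_{u\in U_i}(1+O(\mu))zb_u(x)=O(R\mu)$, because
$\sum_ub_u=0$. Pieces with an edge that avoids $u$ contribute at most
$\sum_{k\ge1}(4\Delta^2\mu)^k=O(\mu)$.
Finally, if $F$ is a star centred at $u$ with leaf set $S\ne\emptyset$, then
\[
  t_{F,u}(x)=z^{\abs S}(1+zb_u(x))\prod_{v\in S}\bigl(K_{uv}((1+zb_v)w)\bigr)(x).
\]
By~\eqref{Kbounds} and Assumption~\ref{assumptions}(c), the factor for $v$ equals
$(K_{uv}w)(x)+O(R\gamma)$, and it is also $O(R)$.
Using the first estimate for one leaf and the second for the others, we find that the stars
contribute $O\bigl(R^{2\Delta}(\sigma_w(x)+R\gamma)\bigr)$.
\end{proof}

We will twice use the following consequence of~\eqref{Kbounds}. If $s\ge0$ satisfies
$\norm s_2=O(\gamma p)$ on each $V_i$, then for every edge $uv$,
\begin{equation}\label{smoothing}
  f=O(R^{-2\Delta-4}+R^{2\Delta}s)\text{ pointwise}
  \quad\Longrightarrow\quad \norm{K_{uv}f}_\infty=O(R^{-2\Delta-4}).
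\end{equation}

\section{Proof of Theorem~\ref{mainthm}}\label{s:proof}

For $T\subseteq V$ put $w^T:=\prod_{x\in T}w_x$. For a power series $\Phi$ in $w$, let
$[w^T]\Phi$ be the coefficient of $w^T$, and put $L(\Phi):=\sum_T[w^T]\Phi$.

Let $\xi=(\xi_x)_{x\in V}$ have independent components distributed as $2e^{i\vartheta}$,
where $\vartheta\in[-\pi,\pi]$ has density $(1+\cos\vartheta)/(2\pi)$. Then
\begin{equation}\label{ximoments}
   \abs{\xi_x}=2,\qquad \E\xi_x=1,\qquad \E\xi_x^j=0\quad(j\ge2).
\end{equation}
Therefore, if $\Phi$ is holomorphic near the closed polydisc of radius $2\norm g_\infty$,
\begin{equation}\label{xitrick}
   \sum_{T\subseteq V}g^T\,[w^T]\Phi=\E\Phi(g\xi).
\end{equation}

\subsection{A system of linear equations}

Fix $y_1,\ldots,y_r\in\mathbb C$ with $\abs{y_i}\le4$, and let $y$ be the function equal to
$y_i$ on $V_i$. Put $\Phi(w):=\Xi(yw)$. For $X\subseteq V$, let $\Phi_X$ be obtained from
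$\Phi$ by setting $w_x=0$ for $x\in X$, and define $Z(X):=L(\Phi_X)$.
Each $Z(X)$ is a polynomial in $z$ with constant term~1, and $Z(V)=1$.

Define a linear operator $\calK$ on functions $\rho$ of subsets of $V$ by
\[
   (\calK\rho)(X):=\sum_{T\subseteq V}\rho(T)\,[w^T](\Phi_X/\Phi).
\]
Since $L(w^T\Phi)=Z(T)$, we have $(\calK Z)(X)=L\bigl((\Phi_X/\Phi)\Phi\bigr)=Z(X)$.

The coefficients $[w^T](\Phi_X/\Phi)$ are polynomials in $z$. They equal~1 when
$T=\emptyset$. When $T\ne\emptyset$ they are divisible by $z$, and they vanish if
$X=\emptyset$. So if $\rho(\emptyset)=0$ and all values of $\rho$ are divisible by $z^m$, then
$(\calK\rho)(\emptyset)=0$ and all values of $\calK\rho$ are divisible by $z^{m+1}$.

For $g\in\mathbb C^V$ put $\rho_g(X):=g^X$. Applying the last observation repeatedly to
$\rho_1-Z/Z(\emptyset)$, where $\rho_1$ is identically~1, we obtain
\begin{equation}\label{coeff}
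   [z^m]\,\frac1{Z(\emptyset)}=[z^m]\,(\calK^m\rho_1)(V)\qquad(m\ge0).
\end{equation}
It remains to bound the polynomial on the right for $\abs z\le R$.

\subsection{A Markov chain on the weights}

Fix $z$ with $\abs z\le R$. By Lemma~\ref{gradient}, $f:=\log\Phi$ is holomorphic near the
closed polydisc of radius~16. Write $f_x$ for $\partial f/\partial w_x$.
Let $\xi'$ be an independent copy of $\xi$. Given $g$ with $\norm g_\infty\le4$, define
\[
  w^{(t)}:=g\xi(1-t+t\xi'),\qquad
  D_x:=\int_0^1f_x(w^{(t)})\,dt,\qquad
  g'_x:=\xi'_x(1-g_x\xi_xD_x).
\]
Note that $\norm{w^{(t)}}_\infty\le16$ for $0\le t\le1$.

\begin{lemma}\label{onestep}
If $\norm g_\infty\le4$, then $\calK\rho_g=\E\rho_{g'}$.
\end{lemma}
\begin{proof}
Let $1_X$ be the indicator function of $X$. Then
\[
  \log(\Phi_X/\Phi)=-\sum_{x\in X}w_x\int_0^1f_x\bigl(w(1-t1_X)\bigr)\,dt .
\]
Hence $\Phi_X/\Phi$ has the same square-free coefficients as
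\begin{equation}\label{product}
  \prod_{x\in X}\Bigl(1-w_x\int_0^1f_x\bigl(w(1-t1_X)\bigr)\,dt\Bigr).
\end{equation}
We claim that these are also the square-free coefficients of
\begin{equation}\label{product2}
  \E\prod_{x\in X}\xi'_x\Bigl(1-w_x\int_0^1f_x\bigl(w(1-t+t\xi')\bigr)\,dt\Bigr).
\end{equation}
Expand both products. In a square-free monomial, each variable $w_{x'}$ is supplied by at
most one of the integrals, and at most once. If it is supplied by one, it comes with a
factor $1-t1_X(x')$ in~\eqref{product} and a factor $1-t+t\xi'_{x'}$ in~\eqref{product2}.
In addition, \eqref{product2} has one factor $\xi'_{x'}$ for each $x'\in X$.
By~\eqref{ximoments},
\[
   \E(1-t+t\xi'_{x'})=1,\qquad \E\,\xi'_{x'}(1-t+t\xi'_{x'})=1-t,\qquad \E\xi'_{x'}=1 .
\]
The claim follows by independence. Now apply~\eqref{xitrick} to~\eqref{product2}.
\end{proof}

\subsection{Bounding the iterates}

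Put $\theta:=R^{-2\Delta-1}$. Call $g$ \textit{bounded} if $\norm g_\infty\le4$. Call it
\textit{balanced} if it is bounded and $\norm{K_{uv}g}_\infty\le\theta$ for every edge $uv$,
in either order. The constant function~1 is balanced.

\begin{lemma}\label{repair}
There are $\Lambda\ge1$ and $\delta>0$ with $\delta\Lambda^2\le1$ such that the following
holds. For every bounded $g$ there is an event $\calE$ of probability at least $1-\delta$,
and for each outcome of $(\xi,\xi')$ a finite expansion
$\rho_{g'}=\sum_jc_j\rho_{g_j}$, such that
\begin{itemize}[noitemsep,topsep=0pt]
\item[(a)] every $g_j$ is bounded and $\sum_j\abs{c_j}\le\Lambda$;
\item[(b)] on $\calE$, every $g_j$ is balanced;
\item[(c)] on $\calE$, if $g$ is balanced then $g'$ is balanced.
\end{itemize}
\end{lemma}
\begin{proof}
Put $s:=\int_0^1\sigma_{w^{(t)}}\,dt$. By Lemma~\ref{gradient} and~\eqref{sigmabounds},
for every outcome,
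\begin{equation}\label{Dbound}
  D_x=O\bigl(R^{-2\Delta-4}+R^{2\Delta}s(x)\bigr),\qquad
  \norm s_\infty=O(1),\qquad \norm s_2=O(\gamma p),
\end{equation}
the last on each $V_i$. Let $\calB:=\{x:\abs{D_x}>\frac18\}$.
On $\calB$ we have $s=\Omega(R^{-2\Delta})$, so $\abs{\calB}=O(R^{4\Delta}\gamma^2pn)$.
Also $\abs{g'_x}\le4$ for $x\notin\calB$, and $g'_x=O(R^{2\Delta})$ for all $x$.

The function $\rho_{g'}$ is affine in each $g'_x$. For $x\in\calB$, write it as $g'_x$ times
its value at $g'_x=1$, plus $1-g'_x$ times its value at $g'_x=0$.
This gives an expansion in which each $g_j$ agrees with $g'$ outside $\calB$ and takes
values in $\{0,1\}$ on $\calB$. Since $1+2\abs{g'_x}\le e^R$, part (a) holds with
\[
   \Lambda=\exp\bigl(O(R^{4\Delta+1}\gamma^2pn)\bigr).
\]

Let $\calE$ be the event that, for every ordered edge $uv$, each of the functions
\[
   K_{uv}(g\xi-g),\qquad K_{uv}(g\xi\xi'-g),\qquad K_{uv}(\xi'-1)
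\]
has modulus at most $\theta/4$ everywhere. There are $O(n^2)$ values to consider.
Each is a sum of independent centred variables, and by~\eqref{Kbounds} the squares of their
bounds sum to $O(1/(pn))$. Assumption~\ref{assumptions}(d) gives $\theta^2pn\ge R\log n$.
So Hoeffding's inequality, applied to real and imaginary parts, shows that $\calE$ fails
with probability at most
\[
   \delta=\exp\bigl(-\Omega(\theta^2pn)\bigr).
\]
As $R^{4\Delta+1}\gamma^2\le\theta^2/R$, we have $\delta\Lambda^2\le1$.

Next, $\abs{(g_j)_x-\xi'_x}\le24\abs{D_x}$ for all $x$. Indeed, the left side is at most
$16\abs{D_x}$ outside $\calB$ and at most~3 on $\calB$.
By~\eqref{Dbound} and~\eqref{smoothing}, $\norm{K_{uv}(g_j-\xi')}_\infty\le\theta/2$.
On $\calE$ this gives $\norm{K_{uv}g_j}_\infty\le\theta/2+\theta/4+\gamma\le\theta$, which
proves~(b).

Finally, suppose that $g$ is balanced and $\calE$ holds.
Since $w^{(t)}=(1-t)g\xi+tg\xi\xi'$, we have $\norm{K_{uv}w^{(t)}}_\infty\le2\theta$, and so
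$s=O(\theta)$. By~\eqref{Dbound}, $D_x=O(1/R)$ for all $x$.
Thus $\calB$ is empty, the expansion has the single term $\rho_{g'}$, and (c) follows
from~(b).
\end{proof}

\begin{lemma}\label{Znonzero}
If $\abs z<R/2$ and $\abs{y_1},\ldots,\abs{y_r}\le4$, then $Z(\emptyset)\ne0$.
\end{lemma}
\begin{proof}
For fixed $z$ with $\abs z\le R$, let $A_m$ and $B_m$ be the suprema of
$4^{-rn}\abs{(\calK^m\rho_g)(V)}$ over balanced $g$ and over bounded $g$, respectively.
Then $A_0,B_0\le1$. By Lemmas~\ref{onestep} and~\ref{repair},
\[
   A_{m+1}\le A_m+\delta\Lambda B_m,\qquad B_{m+1}\le\Lambda A_m+\delta\Lambda B_m .
\]
Since $\delta\Lambda^2\le1\le\Lambda$, induction gives $A_m\le2^m$ and $B_m\le2^m\Lambda$.
Hence $\abs{(\calK^m\rho_1)(V)}\le4^{rn}2^m$ throughout $\abs z\le R$.
By~\eqref{coeff} and Cauchy's estimate, the coefficient of $z^m$ in $1/Z(\emptyset)$ has
modulus at most $4^{rn}(2/R)^m$. So $1/Z(\emptyset)$ is holomorphic for $\abs z<R/2$.
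\end{proof}

\subsection{Completion of the proof}

Let $\mathcal F$ be a family of vertex-disjoint pieces that covers $k_i$ vertices of $U_i$
for each $i$. Applying $L$ to $\prod_{F\in\mathcal F}t_F(yw)$ retains exactly the terms in
which the covered vertices have distinct images. The result is
\[
   \prod_{i=1}^r\frac{(n)_{k_i}\,y_i^{k_i}}{n^{k_i}}\cdot
   \E\prod_{F\in\mathcal F}\omega_F(\pi),
\]
where $\omega_F(\pi)$ means $\omega_F$ evaluated at $x_u=\pi u$.
By~\eqref{expand}, $P(z)$ is therefore obtained from $Z(\emptyset)$, regarded as a
polynomial in $y_1,\ldots,y_r$, by replacing each $y_i^k$ with $n^k/(n)_k$.
This polynomial has degree at most $n$ in each variable. By Lemma~\ref{Znonzero}, for
$\abs z<R/2$ it has no zero in the closed polydisc of radius~4.
Applying Lemma~\ref{szego} to one variable at a time shows that $P(z)\ne0$.

Finally, $P(0)=1$ and $P$ has degree at most $e(H)+rn\le\Delta rn$.
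If $\zeta_1,\zeta_2,\ldots$ are its zeros, then $a_k=-k^{-1}\sum_j\zeta_j^{-k}$.
Hence $\abs{a_k}\le\Delta rn(2/R)^k$, and summing over $k\ge m$ completes the proof of
Theorem~\ref{mainthm}.\qed

\section{Dense graphs}\label{s:dense}

In this section we prove Theorem~\ref{detthm}. Take $r=1$ and $z=1$, with the weights
in~\eqref{scaling}, and write $K$ for the common kernel $K_{uv}$.
As in the proof of Theorem~\ref{blowup}, Assumptions~\ref{assumptions} hold with
$p=\alpha^3$, and $R$ is a constant that is as large as we wish when $\eps$ is small.
In particular, $K=O(1)$.

Put $\Psi(w):=\bar w^{\,n}\,\Xi(w/\bar w)$. By~\eqref{expand} and~\eqref{scaling},
$\Psi(w)$ is a positive constant times $\hom(w/h)$. So $\Psi$ is a homogeneous polynomial
of degree $n$ with nonnegative coefficients. Since $\emb(H,G)=[w^V]\hom(w)$, and the claimed
formula is preserved by these rescalings, we may work with $\Psi$ in place of $\hom$.

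\begin{lemma}\label{saddle}
There is a real vector $w^*$ with mean~1 and $\norm{w^*-1}_\infty=O(1/R)$ such that
$w_x\,\partial\log\Psi/\partial w_x=1$ at $w=w^*$ for all $x$.
\end{lemma}
\begin{proof}
Consider the compact convex set of real $w$ with $\norm{w-1}_\infty\le\frac12$ and
$\norm{Kw}_\infty\le\theta$. For such $w$, let $a$ be the gradient of $\log\Xi$ at $w$, let
$\kappa$ be the mean of $wa$, and put $w':=1/(1+a-\kappa)$.
Lemma~\ref{gradient} and~\eqref{sigmabounds} give $\norm a_\infty=O(1/R)$ and
$\kappa=O(R^{-2\Delta-4})$. Thus $\norm{w'-1}_\infty=O(1/R)$, and
$w'-1=O(R^{-2\Delta-4}+R^{2\Delta}\sigma_w)$ pointwise.
By~\eqref{smoothing}, $\norm{Kw'}_\infty\le\theta$.
Brouwer's theorem now gives a fixed point $w=w^*$.

Averaging $w(1+a-\kappa)=1$ gives $(\bar w-1)(1-\kappa)=0$, so $\bar w=1$.
At such a point, $\partial\log\Psi/\partial w_x=1+a_x-\kappa$.
\end{proof}

Hence $e^\beta=w^*/h$ solves~\eqref{betaeqn}. Define
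\[
   \Theta(\eta):=\frac{\Psi\bigl(w^*(1+\eta-\bar\eta)\bigr)}{\Psi(w^*)}
      =\E\prod_{x\in V}(1+\eta_x-\bar\eta)^{N_x},\qquad S:=\log\Theta .
\]

\begin{lemma}\label{analytic}
There is $c=c(\Delta,\alpha)>0$ such that $S$ is holomorphic, with $\abs S\le n$, on the set
of $\eta=\eta'+\eta''$ with $\norm{\eta'}_\infty\le24$ and $\norm{\eta''}_1\le c$.
Moreover, $S=O(n/R)$ when $\eta''=0$.
\end{lemma}
\begin{proof}
The mean of $w^*(1+\eta-\bar\eta)$ is $m=1+O(1/R)$, by Lemma~\ref{saddle}. We have
\[
   S(\eta)=n\log m+\log\Xi(w'+w'')-\log\Xi(w^*),
\]
where $w':=w^*(1+\eta'-\bar\eta)/m$ and $w'':=w^*\eta''/m$.
For $c\le1$, these satisfy $\norm{w'}_\infty\le64$ and $\norm{w''}_1\le2c$.
If $\eta''=0$, Lemma~\ref{gradient} gives the result.

In general, let $F$ be a piece with $k\ge1$ edges. Expand $t_F(w'+w'')$ according to the set
of vertices that receive $w''$; there are at most $4^k$ such sets.
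If the set has size $j$, take an induced matching that avoids it and has at least
$(k-\Delta j)/(2\Delta^2)$ edges. Condition on the other variables and use
$\norm K\le\gamma$ for each edge of the matching. Since $K=O(1)$, the term has modulus at most
\[
   O(1)^k\,c^{\,j}\,\gamma^{\max\{0,k-\Delta j\}/(2\Delta^2)}\le O(1)^k\,c^{k/\Delta},
\]
provided $\gamma\le c^{2\Delta}$. For a single vertex, $t_F(w'+w'')=O(\gamma+c)$.
So Lemma~\ref{polymer} applies with $\mu=O(c^{1/\Delta})$, and a small choice of $c$ gives
$\abs S\le n$.
\end{proof}

Write $S=\sum_jS_j$, where $S_j$ is homogeneous of degree $j$.
By~\eqref{betaeqn} and $\Sigma1=0$, we have $S_0=S_1=0$ and
\[
   S_2(\eta)=\tfrac12\eta\trans Q\eta,\qquad Q:=\Sigma+J/n-I .
\]
From now on let $\eta:=\xi-1$. Its components are independent and satisfy
$\abs{\eta_x}\le3$, $\E\eta_x=0$ and $\E\eta_x^2=-1$.
Put $Y:=\sum_{j\ge3}4^j\abs{S_j(\eta)}$.

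\begin{lemma}\label{moments}
The entries of $Q$ are $O(1/n)$ and its eigenvalues are $O(R^{-1/3})$. Also
$\E Y^2=O(1/n)$, $\E e^{4Y}=O(1)$ and $\E e^{64\abs{S_2(\eta)}}=O(1)$.
The last bound also holds when $\eta$ is replaced by a standard real Gaussian vector.
\end{lemma}
\begin{proof}
Write $S_j(\eta)=\sum c_{x_1\cdots x_j}\eta_{x_1}\cdots\eta_{x_j}$ with symmetric
coefficients. Apply Cauchy's estimate and Lemma~\ref{analytic} in the coordinate directions
$x_1,\ldots,x_j$, each with radius $cn/j$. This gives
\[
   \abs{c_{x_1\cdots x_j}}\le\frac{n}{j!}\Bigl(\frac j{cn}\Bigr)^{j}
   \le n\Bigl(\frac e{cn}\Bigr)^{j}.
\]
The last part of Lemma~\ref{analytic} gives $S_j=O(8^{-j}n/R)$ on the polydisc of radius~3.
For $j=2$, these two bounds and Lemma~\ref{cutnorm}, applied to the kernel $nQ$, prove the
claims about $Q$. Thus $\tr Q$ and $\tr Q^2$ are $O(1)$.

Write $\eta=a+ia'$ with $a,a'$ real. Then $S_2(\eta)$ is a fixed linear combination of the
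values of the quadratic form $Q$ at $a$, $a'$ and $a+a'$. Each of these vectors has
independent, bounded, centred components. Theorem~\ref{HW} therefore gives the exponential
moment of $S_2$ when $R$ is large, and it applies to the Gaussian vector too.

Let $q$ be even. In the expansion of $\E\abs{S_j(\eta)}^q$, only those sequences of
$\ell=jq$ indices in which no index occurs exactly once can contribute.
There are at most $2^\ell(n\ell)^{\ell/2}$ of them. This is trivial if $\ell>n$, and otherwise
follows by choosing the at most $\ell/2$ positions where an index occurs for the first time.
With $u:=q/n$ and a constant $C$, we deduce that
\[
   4^j\bigl(\E\abs{S_j(\eta)}^q\bigr)^{1/q}
   \le n\min\bigl\{(Cju)^{j/2},\;C2^{-j}/R\bigr\}.
\]
Sum over $j\ge3$, using the first bound when $Cju\le\frac14$ and the second otherwise.
This gives $(\E Y^q)^{1/q}=O(nu^{3/2})$, and $q=2$ yields $\E Y^2=O(1/n)$.
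The second bound alone gives $Y=O(n/R)$. A weighted geometric mean of the two estimates is
$(\E Y^q)^{1/q}=O(qR^{-1/3})$. Hence $\E e^{4Y}=O(1)$ for large $R$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{detthm}]
By Lemma~\ref{moments}, $I+Q$ is positive definite and $\log\det(I+Q)=O(1)$.
So the convex function $\log\hom(e^\beta)-\sum_x\beta_x$ has Hessian of rank $n-1$ at our
solution of~\eqref{betaeqn}, which proves uniqueness.

The polynomial $\Theta$ has degree at most $n$; let $\Theta_k$ be its homogeneous parts.
Then $\Psi(w^*w)/\Psi(w^*)=\sum_k\bar w^{\,n-k}\Theta_k(w)$, and
\[
   [w^V]\,\bar w^{\,n-k}\Theta_k(w)=\frac{(n-k)!}{n^{n-k}}\,L(\Theta_k)
   =\frac{n!}{n^n}\,\frac{n^k}{(n)_k}\,\E\Theta_k(\xi).
\]
Let $\Gamma$ be independent of $\xi$ with density $t^ne^{-t}/n!$ for $t>0$, and put
$y:=n/\Gamma$. Then $\E y^k=n^k/(n)_k$ for $k\le n$.
Since $\Theta$ is unchanged by adding a constant to its argument,
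\[
   [w^V]\Psi(w)=\frac{n!}{n^n}\,\frac{\Psi(w^*)}{\prod_xw^*_x}\;\E\Theta(y\eta).
\]
We must show that $\E\Theta(y\eta)=\det(I+Q)^{-1/2}+o(1)$.

As a polynomial in $y$, $\Theta(y\eta)$ has degree at most $n$ and modulus at most
$e^{O(n/R)}$ for $\abs y\le4$. By the maximum principle, its modulus is at most
$e^{O(n/R)}(y/4)^n$ for $y>4$. Since $\E(y/4)^n=(n/4)^n/n!\le(e/4)^n$, the event $y>4$
contributes $o(1)$.

On the event $y\le4$ we have $\abs{\Theta(y\eta)}\le e^{16\abs{S_2(\eta)}+Y}$, which has
bounded second moment by Lemma~\ref{moments}. On the same event,
\[
  \abs{S(y\eta)-S_2(\eta)}\le\abs{y^2-1}\,\abs{S_2(\eta)}+Y ,
\]
and the right side tends to $0$ in probability.
Hence $\E\Theta(y\eta)=\E e^{S_2(\eta)}+o(1)$.

Let $\zeta$ be a standard real Gaussian vector. For fixed $k$, expand $\E S_2(\eta)^k$ and
$\E S_2(i\zeta)^k$ as sums over sequences of $2k$ indices.
Sequences in which some index occurs just once contribute nothing.
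Those in which every index that occurs does so exactly twice contribute equally, because
$\E\eta_x^2=-1$. The rest have at most $k-1$ distinct indices, so their total is $O_k(1/n)$.
The exponential moments in Lemma~\ref{moments} allow us to sum over $k$. Therefore
\[
  \E e^{S_2(\eta)}=\E e^{-\frac12\zeta\trans Q\zeta}+o(1)=\det(I+Q)^{-1/2}+o(1).\qedhere
\]
\end{proof}

\section{Coefficients and an example}\label{s:examples}

Consider the setting of Theorem~\ref{regularthm}, and regard $K$ as a matrix with zero
diagonal. Its row sums vanish, so $a_1=0$. Consequently $a_2$ and $a_3$ are the coefficients
of $z^2$ and $z^3$ in $P(z)$. Put
\[
  s_2:=\sum_{x,y}K_{xy}^2=(n)_2\,\frac{1-p}p,\qquad
  s_3:=\sum_{x,y}K_{xy}^3=s_2\,\frac{1-2p}p,\qquad T:=\tr K^3 .
\]
Let $\langle F\rangle$ be the number of subgraphs of $H$ isomorphic to $F$, and let $P_k$ be
the path with $k$ vertices. Summing out the leaves gives
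\begin{align*}
 a_2&=-\langle P_3\rangle\frac{s_2}{(n)_3}+\langle2K_2\rangle\frac{2s_2}{(n)_4},\\
 a_3&=\langle K_3\rangle\frac{T}{(n)_3}+\langle K_{1,3}\rangle\frac{2s_3}{(n)_4}
      +\langle P_4\rangle\frac{s_3-T}{(n)_4}\\
    &\qquad+\langle P_3+K_2\rangle\frac{2T-4s_3}{(n)_5}
      +\langle3K_2\rangle\frac{16s_3-8T}{(n)_6}.
\end{align*}
If $H$ is $\Delta$-regular, then
$a_2=-\frac{1-p}{4p}\bigl(\Delta(\Delta-2)+O(1/n)\bigr)$.
The first term of $a_3$ can have order $n$.

To illustrate Theorem~\ref{detthm}, let $H$ be a union of $n/3$ disjoint triangles, and
suppose that every vertex of $G$ lies in the same number of triangles.
Then $\beta=0$ solves~\eqref{betaeqn}. The matrix $B$ with entries
$nA_{xy}(A^2)_{xy}/\tr A^3$ is doubly stochastic, and $\Sigma=I+2B-3J/n$. Hence
\[
   \emb(H,G)\sim\sqrt3\;\frac{n!}{n^n}\,(\tr A^3)^{n/3}\,\det(I+2B)^{-1/2}.
\]
For $G=K_n$ the right side is asymptotic to $n!$, as it must be.
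For a Paley graph whose order is a power of~9, it is asymptotic to $n!\,2^{-n}$.

We have proved the closed formula only for dense $G$. In the sparse range, the count is
given by the series in Theorem~\ref{regularthm}. We have made no attempt to optimise the
exponent $1/(18\Delta^3)$.

\begin{appendices}
\section{Matrices and polynomials}

This appendix contains three facts that are independent of the rest of the paper.

\begin{lemma}\label{cutnorm}
Let $K$ be a real kernel with $\abs K\le C$. Suppose that $\abs{\langle f,Kg\rangle}\le\eps$
for all real $f,g$ with $\norm f_\infty,\norm g_\infty\le1$. Then $\norm K^3\le C^2\eps$.
\end{lemma}
\begin{proof}
Assume $K\ne0$ and let $f,g$ be unit singular functions for the singular value $\norm K$.
From $Kg=\norm Kf$ we get $\norm f_\infty\le C/\norm K$, and similarly for $g$.
So $\norm K=\langle f,Kg\rangle\le\eps C^2/\norm K^2$.
\end{proof}

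A bound $\eps$ for indicator functions $f,g$ implies the hypothesis with $4\eps$.

\begin{lemma}\label{szego}
If $\sum_{k=0}^nc_ky^k$ has no zero with $\abs y\le4$, then
$\sum_{k=0}^nc_kn^k/(n)_k\ne0$.
\end{lemma}
\begin{proof}
Szeg\H o's composition theorem~\cite[\S16]{Marden}, applied to reversed polynomials, says the
following. If $\sum_k\binom nk\alpha_ky^k$ has no zero with $\abs y\le\rho_1$, and
$\sum_k\binom nk\beta_ky^k$ has no zero with $\abs y\le\rho_2$, then
$\sum_k\binom nk\alpha_k\beta_ky^k$ has no zero with $\abs y\le\rho_1\rho_2$.
Take $\beta_k=n^k/(n)_k$, so that the second polynomial is $E(y)=\sum_{k\le n}(ny)^k/k!$.
For $\abs y\le\frac14$,
\[
  \abs{1-e^{-ny}E(y)}=\frac{n^{n+1}}{n!}\Bigl\lvert\int_0^yt^ne^{-nt}\,dt\Bigr\rvert
  \le\tfrac14\bigl(e^{5/4}/4\bigr)^n<1 .
\]
So we may take $\rho_1=4$ and $\rho_2=\frac14$.
\end{proof}

\begin{thm}[Hanson--Wright inequality~\cite{RV}]\label{HW}
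Let $a$ be a real random vector with independent centred components whose subgaussian norms
are at most $C$. There is $c=c(C)>0$ such that, for every nonzero real symmetric matrix $Q$
with spectral radius $\varrho$ and every $t>0$,
\[
  \operatorname{Prob}\bigl(\abs{a\trans Qa-\E a\trans Qa}>t\bigr)
  \le2\exp\bigl(-c\min\{t^2/\tr Q^2,\;t/\varrho\}\bigr).
\]
\end{thm}
\end{appendices}

\end{document}
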